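# Boundary regularity and smooth free boundaries for the monopolist's problem in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Rochet–Choné model of monopolist pricing minimizes a perturbed Dirichlet energy among nonnegative convex functions. Its planar theory has rested on unproved hypotheses about regularity at the fixed boundary. We show that the minimizer is $C^1$ up to the boundary of every bounded convex planar domain. Near each tame bunch it is $C^{1,1}$ up to the boundary, and the free boundary is smooth, or analytic, when the fixed boundary is. On the squares $(a,a+1)^2$, $a\ge0$, the minimizer is globally $C^{1,1}$, and blunt bunching occurs exactly when $a$ exceeds a threshold $a_0\in(\frac1{10},1)$.

## 1. Introduction

A monopolist with quadratic costs, facing consumers spread uniformly over a bounded open convex set $\Omega\subset\mathbf R^2$, is led to the following problem of Rochet and Choné [RC]:
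$$
\text{minimize } L[u]=\int_\Omega\Big(\tfrac12|Du-x|^2+u\Big)dx\quad\text{over convex } u:\overline\Omega\to[0,\infty). \tag{1.1}
$$
Throughout, $u$ is the unique minimizer. Consumer $x$ buys the product $Du(x)$.

The contact sets of $u$ with its tangent planes are called *leaves*, and $Z=\{u=0\}$ is the exclusion region. A *ray* is a one-dimensional leaf meeting $\Omega$. A ray with both ends on $\partial\Omega$ is a *chord*. If only one end is on $\partial\Omega$, that end is the *foot* and the other is the *tip*. Let $\Omega_1$ be the union of the rays and $\Omega_2$ the set of points of $\Omega$ whose leaf is a singleton. The free boundary is $\Gamma=\Omega\cap\partial\Omega_1\cap\partial\Omega_2$. With $\mathbf n$ the outer unit normal, the *normal distortion* is $g=(Du-x)\cdot\mathbf n$.

It is known that $u$ is Lipschitz on $\overline\Omega$ (Choné; see [CL] and [MRZ, Lemma A.1]) and that $u\in C^{1,1}_{\rm loc}(\Omega)$ (Caffarelli and Lions; see [MRZ2]). McCann, Rankin and Zhang [MRZ] developed a planar theory under two further hypotheses: that $u\in C^1(\overline\Omega)$, and that $u$ is $C^{1,1}$ up to the boundary near the ray being studied. Their classification on squares assumes $u\in C^{1,1}(\overline\Omega)$. An earlier version of [MRZ] contained a boundary $C^{1,1}$ estimate, but the October 2026 revision withdraws it and reports a counterexample on a triangle [MRZ, §1.5]. The global regularity theorems of Chen, Figalli and Zhang [CFZ] use the withdrawn estimate.

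We prove the hypotheses of [MRZ, Theorems 1.3 and 1.5], and strengthen the conclusions of both theorems.

### 1.1. Results on general planar domains

**Theorem 1.1 (The product allocation is continuous up to the fixed boundary).** *For every bounded open convex $\Omega\subset\mathbf R^2$, $u\in C^1(\overline\Omega)$.*

This was asserted in [RC, CL] and again in [CFZ, Theorem 1.1]. By the account in [MRZ, §1.5], none of these proofs is complete.

Following [MRZ], a ray with foot $x_0$ is *tame* if $\partial\Omega$ is $C^1$ near $x_0$ and $g(x_0)>0$.

**Theorem 1.2 (The tame free boundary is smooth).** *Let $x_0$ be the foot of a tame ray.*

1. *All boundary points near $x_0$ are feet of tame rays. The length $R$ of these rays is continuous, and their tips form $\Gamma$ near the tip of the given ray. On a neighbourhood of that ray in $\overline\Omega$, $u$ is $C^{1,1}$.*
2. *If $\partial\Omega$ is $C^{1,1}$ near $x_0$, then $R$ is Lipschitz near $x_0$.*
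3. *If $\partial\Omega$ is $C^\infty$ (respectively analytic) near $x_0$, then so is $R$. Near the tip, $\Gamma$ is then a $C^\infty$ (respectively analytic) curve transversal to the rays.*

Part (2) solves the problem posed after [MRZ, Theorem 1.3]. The best earlier results were that the tame free boundary is $C^1$ [CFZ] and is smooth outside a closed nowhere dense set [MOR]. Both require boundary $C^{1,1}$ regularity.

### 1.2. The bifurcation along the family of squares

For $\Omega=(a,a+1)^2$ put
$$
T_s=\{x\in\overline\Omega: x_1+x_2\le 2a+s\},\qquad G(s)=\frac1{2s}-\frac{3s}4,
$$
and let $\Lambda_s$ be the hypotenuse of $T_s$. Rays of the form $\Lambda_s$ are called *blunt*.

**Theorem 1.3 (Regularity on squares and a single onset of blunt bunching).** *For every $a\ge0$, the minimizer on $(a,a+1)^2$ belongs to $C^{1,1}(\overline\Omega)$. There are $0<s_0\le s_1\le s_2\le1$, with $s_1<1$, such that:*

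1. *$Z$ contains $T_{s_0}$ and meets the left edge in $\{a\}\times[a,a+s_0]$.*
2. *The chords are the $\Lambda_s$ with $s_0<s\le s_1$, and $Du=(a-G(s))(1,1)$ on them. If there are any, then $Z=T_{s_0}$ and $G(s_0)=a$.*
3. *The remaining rays issue from the points $(a,a+t)$ with $s_1<t<s_2$, and from their mirror images in the diagonal. They exist exactly when $a>0$. They are tame, those on the left edge have slopes increasing in $(-1,0)$, and their tips form two analytic arcs. Moreover $g=0$ on the top and right edges and at $(a,a+t)$ for $t>s_2$.*
4. *There is $a_0\in(\frac1{10},1)$ such that blunt rays exist if and only if $a>a_0$. For $a\ge a_0$ one has $G(s_1)=a_0$, and outside $T_{s_1}$ the minimizer is independent of $a$, up to translating $\Omega$ and adding an affine function.*

The blunt profile goes back to [RC], and the one-ended rays to McCann and Zhang [MZ, MZ2]. Assuming $u\in C^{1,1}(\overline\Omega)$, [MRZ] obtained the configuration in (1)–(3), without the analyticity. They also showed that blunt rays exist for $a\ge\frac{11}2-\sqrt2$ and not for small $a$, and predicted a single threshold. For asymptotics as $a\to\infty$ on general domains, see O'Brien [O].

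**Remark 1.4 (What remains open).** We do not decide whether $s_2<1$ for all $a$; the proofs cover both possibilities. Nor do we prove global $C^{1,1}$ regularity on other domains with $|Z|>0$, or Theorem 1.1 in higher dimensions.

### 1.3. Plan of the paper

Section 2 derives a balance law along almost every ray, using no boundary regularity. Section 3 integrates it to prove Theorem 1.1. In Section 4 we show that tame rays spread, and bound their lengths from below by barriers. Section 5 completes the proof of Theorem 1.2 with a holomorphic hodograph transform. Section 6 treats the squares.

We write $u_i=\partial u/\partial x_i$, let $\xi^\perp$ be the counterclockwise rotation of $\xi$ by $\pi/2$, and set $\xi\times\eta=\xi^\perp\cdot\eta$.

## 2. Localization and the balance of mass along rays

### 2.1. The variational derivative

Almost every $x\in\partial\Omega$ is *regular*, meaning that $\partial\Omega$ and $u|_{\partial\Omega}$ are differentiable at $x$. There the subgradients of $u$ relative to $\overline\Omega$ form a half-line $Y(x)+[0,\infty)\mathbf n$, and $Y$ is the inner trace of $Du$ [MRZ, §1.1]. Put $Y=Du$ in $\Omega$. Until Theorem 1.1 is proved, $g$ means $(Y-x)\cdot\mathbf n$, and we ignore subsets of $\partial\Omega$ of zero length.

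The first variation of $L$ is the finite signed measure
$$
d\sigma=(3-\Delta u)\,dx|_\Omega+g\,d\mathcal H^1|_{\partial\Omega},
$$
whose total mass is $|\Omega|$. Since $L$ is convex, minimality is equivalent to
$$
\int u\,d\sigma=0\quad\text{and}\quad\int w\,d\sigma\ge0\ \text{ for all Lipschitz convex }w\ge0. \tag{2.1}
$$
A Borel set is *saturated* if it is a union of level sets of $Y$. The next lemma is the localization of [RC]; we prove it by the method of [MRZ, Appendix A].

**Lemma 2.1 (Localization).**

1. *$g\ge0$ almost everywhere.*
2. *$Z$ is a level set of $Y$, and $\sigma(Z)=|\Omega|$. It is either two-dimensional or a segment of $\partial\Omega$. No other leaf is two-dimensional.*
3. *If $A$ is saturated and misses $Z$, then $\int_Aw\,d\sigma\ge0$ for continuous convex $w$. Equality holds for affine $w$ and for $w=u$.*

*Proof.* If an affine function $\phi$ is positive on $Z$, then $u+\epsilon\phi\ge0$ for small $\epsilon>0$, so $\int\phi\,d\sigma\ge0$. Hence the barycenter $z_*$ of $\sigma/|\Omega|$ lies in $Z$. Subtracting from a convex $w$ a support at $z_*$ gives $\int w\,d\sigma\ge|\Omega|w(z_*)$.

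By Strassen's theorem [S], compactly supported probability measures in convex order are the marginals of a martingale. So there are random points $X,X'$, with laws proportional to $\sigma_-+|\Omega|\delta_{z_*}$ and $\sigma_+$, such that $E(X'|X)=X$. These laws are mutually singular, so $X'\ne X$ almost surely. Since $Eu(X')=Eu(X)$, almost surely every affine support at $X$ touches $u$ at $X'$.

Suppose $X\in\Omega$. Then $Y(X')=Y(X)$, because at a regular boundary point a subgradient $Y+\lambda\mathbf n$ with $\lambda>0$ has no contact point in $\Omega$.

Suppose $X\in\partial\Omega$. Then $X$ lies in the relative interior of a maximal segment $S\subset\partial\Omega$ on which $u$ is affine, and $X'\in S$. There are countably many such segments, and $Y$ and $g$ are constant on the relative interior of each. Thus again $Y(X')=Y(X)$. If $X$ visits the relative interior of $S$ with positive probability, then $\sigma_+(S)>0$, so $g>0$ there. This proves (1).

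For saturated $A$, Jensen's inequality on the event $\{X\in A\}=\{X'\in A\}$ gives
$$
\int_Aw\,d\sigma\ge|\Omega|\,w(z_*)1_A(z_*),
$$
with equality for affine $w$ and for $u$. So every level set of $Y$ has zero mass, except the one through $z_*$. By (1), a two-dimensional level set has positive mass.

The exceptional level set has mass $|\Omega|$, so it is two-dimensional or a boundary segment. On it $\sigma\ge0$, with barycenter $z_*$ in its relative interior. As $u$ is affine and nonnegative there and $u(z_*)=0$, this level set is $Z$. ∎

Every Borel subset of $\Omega_2$ is saturated. Hence $\Delta u=3$ almost everywhere on $\Omega_2$.

### 2.2. Rays crossing a segment

Let $x(s)$ parametrize a segment $\Sigma\subset\Omega$ by arclength. Let $E$ be the set of $s$ for which $x(s)$ lies in the relative interior of a ray transversal to $\Sigma$. Write that ray as
$$
\{x(s)+r\xi(s): r_-\le r\le r_+\},\qquad \xi=(\cos\theta,\sin\theta),\quad \xi\times x'>0,
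$$
and put $R=r_+-r_-$ and $y(s)=Du(x(s))$.

Rays do not cross. So $\theta$ is Lipschitz on each of the sets where $|r_\pm|$ and $\xi\times x'$ exceed $1/k$, $k\in\mathbf N$; cf. [CFM, Lemma 16]. Derivatives in $s$ are taken along these sets. The coordinates $(r,s)$ have Jacobian
$$
J(r,s)=\xi\times x'+r\theta',
$$
which is positive for $r_-<r<r_+$ and at most $1$ at $r=0$. Differentiating $Du(x(s)+r\xi(s))=y(s)$ gives, almost everywhere,
$$
D^2u=\Delta u\;\xi^\perp\otimes\xi^\perp,\qquad y'=q\,\xi^\perp,\qquad q(s)=J\,\Delta u\ge0 .
$$

Countably many segments $\Sigma$ account for all rays, so the ends of rays have zero area. By Fubini's theorem, almost every translate of a segment is therefore *generic*: at almost every point of it outside $E$, the derivative of $Du$ along the segment has length at most $3$.

**Lemma 2.2 (Balance along a ray).** *The pull-backs of $g\,d\mathcal H^1$ to $E$ by the two endpoint maps have densities $\beta_\pm\ge0$. With $J_\pm=J(r_\pm,s)$, almost every $s\in E$ satisfies*
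$$
q=2J_-+J_++\frac{2\beta_-}R=J_-+2J_++\frac{2\beta_+}R,\qquad \beta_--\beta_+=\frac R2(J_+-J_-)=\frac{R^2}2\theta'. \tag{2.2}
$$

*Proof.* Apply Lemma 2.1(3) to the union of the rays over an arbitrary Borel subset of $E$. The choice $w=1$ shows that the pull-backs are absolutely continuous. The choices $w=1,x_1,x_2$ show that, for almost every $s$, the measure
$$
(3J-q)\,dr+\beta_-\delta_{r_-}+\beta_+\delta_{r_+}
$$
on $[r_-,r_+]$ annihilates affine functions. Test it with $r_+-r$ and $r-r_-$. ∎

The unique continuation argument below also appears in [MZ2, MRZ].

**Lemma 2.3 (Rigidity in the absence of normal distortion).**

1. *If $A$ is saturated, misses $Z$, and $g=0$ a.e. on $A\cap\partial\Omega$, then $\Delta u=3$ a.e. on $A$.*
2. *Let $\Delta u=3$ on a connected open set $O$. Suppose $O$ contains a half-disc whose diameter lies on a line $l$ and in the contact set of an affine support $P$. Then $u=P+\frac32\operatorname{dist}(\cdot,l)^2$ on $O$.*
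3. *The equation $\Delta u=3$ cannot hold on a neighbourhood of an end of a ray.*

*Proof.* For (1), $\beta_\pm=0$ in (2.2) gives $q=3J$. In (2), the difference of the two sides is harmonic and has zero Cauchy data on the diameter, so it vanishes. By (2), the ray in (3) would continue past its end. ∎

If a ray were compactly contained in $\Omega$, all nearby leaves would be too, and (1) would contradict (3). So every ray reaches $\partial\Omega$, and consequently $\Omega_2$ is open. On $\Omega_2$ the functions $u_{ee}\ge0$ are harmonic, so $D^2u>0$ there. This recovers the planar case of [MRZ, Theorem 1.1].

### 2.3. Chords

Consider a chord on which $Du=y$. Suppose its ends are regular, or that $u\in C^1(\overline\Omega)$. Each of the two components $T$ of its complement in $\overline\Omega$ is saturated. So $\sigma(T)=|\Omega|$ if $T$ contains $Z$, and $\sigma(T)=0$ otherwise. The divergence theorem gives
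$$
\sigma(T)=3|T|+\int_{T\cap\partial\Omega}(y-x)\cdot\mathbf n\,d\mathcal H^1. \tag{2.3}
$$
The following is a version of a lemma in [CFZ, §2].

**Lemma 2.4 (Chords are not short).** *There is $R_0>0$ such that every chord whose ends are regular points with $g\ge0$ has length at least $R_0$.*

*Proof.* A short chord cuts off a small cap $T$ along a short arc, whose normals lie in an open half-circle. Each normal on the arc is therefore a nonnegative combination of the normals $\mathbf n_\pm$ at the ends $x_\pm$. For $x\in\overline\Omega$ we have $(y-x)\cdot\mathbf n_\pm\ge(y-x_\pm)\cdot\mathbf n_\pm\ge0$. Thus (2.3) gives $0<\sigma(T)<|\Omega|$, which is impossible. ∎

## 3. Continuity of the product allocation at the fixed boundary

*Proof of Theorem 1.1.* Fix $x_0\in\partial\Omega$ and a unit vector $e$ pointing from $x_0$ to a point of $\Omega$. There is $c>0$ such that $\operatorname{dist}(x+se,\partial\Omega)\ge cs$ for $x\in\Omega$ near $x_0$ and small $s>0$. We claim that
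$$
Du(x+he)-Du(x)\to0\quad\text{as }(x,h)\to(x_0,0),\ x\in\Omega,\ h>0. \tag{3.1}
$$
Since $Du$ is continuous at each point $x_0+he$, this shows that $Du$ has a limit at $x_0$, which proves the theorem.

We may assume that $\Sigma=[x,x+he]$ is generic. Then
$$
|Du(x+he)-Du(x)|\le3h+\int_Eq\,ds .
$$
Let $J_0\le J_1$ be the values $J_\pm$ in increasing order, and put $\beta=\min(\beta_-,\beta_+)$. By (2.2),
$$
q=J_0+2J_1+2\beta/R,
$$
and the *narrow* end, where $J=J_0$, carries boundary mass at least $R(J_1-J_0)/2$. Let $A$ be the union of the rays over $E$.

*Step 1. (The area of $A$ tends to zero.)* Since $J_0\le1$,
$$
|A|=\int_E\frac R2(J_0+J_1)\,ds\le h\operatorname{diam}\Omega+\int_E\frac R2(J_1-J_0)\,ds .
$$
Fix $\epsilon>0$ and suppose $\Sigma\subset B_\epsilon(x_0)$. Rays whose narrow end lies in $B_{2\epsilon}(x_0)$ contribute at most $\int_{B_{2\epsilon}(x_0)\cap\partial\Omega}g\le C\epsilon$ to the last integral. For the others, $\epsilon|\theta'|\le J(0,s)-J_0\le1$. As $J_1-J_0=R|\theta'|$, they contribute at most $Ch/\epsilon$. Hence $|A|\to0$.

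*Step 2. (The Jacobian terms.)* The ray through $x+se$ reaches $\partial\Omega$, so $R\ge cs$. Each of its points $z$ therefore satisfies $|z-x|\le CR$, and
$$
\int_E(J_0+2J_1)\,ds\le4\int_A\frac{dz}{R}\le C\int_A\frac{dz}{|z-x|}\le C|A|^{1/2}\to0 .
$$

*Step 3. (The remaining term.)* For almost every $s$ with $\beta>0$, the ray is a chord with regular ends at which $g>0$. So $R\ge R_0$, and it suffices to show that $\int_E\beta\,ds\to0$.

Let $S$ be the maximal segment of $\partial\Omega$ having $x_0$ in its relative interior, or $S=\{x_0\}$ if there is none. Put
$$
V_\epsilon=\big(\partial\Omega\cap B_\epsilon(x_0)\big)\cup\{z\in\partial\Omega\setminus S:\operatorname{dist}(z,S)<\epsilon\}.
$$
Every chord passing sufficiently close to $x_0$ has an end in $V_\epsilon$. Otherwise a limit of chords with no end in $V_\epsilon$ would have $x_0$ in its relative interior, and so would lie in $S$. The approximating chords would then have both ends in $S$, which is absurd.

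Hence $\limsup\int_E\beta\,ds\le\|g\|_\infty\mathcal H^1(V_\epsilon)$. The right side tends to zero with $\epsilon$, which proves (3.1). ∎

From now on the leaves are the level sets of $Du$ on $\overline\Omega$. Indeed, $Du$ is constant on the relative interior of any segment along which $u$ is affine, hence on its closure. The leaves are disjoint and compact. They are *upper semicontinuous*: if $x_k\to x$, all limit points of the leaves of $x_k$ lie in the leaf of $x$.

## 4. Tame arcs and lower bounds for the lengths of rays

An open $C^1$ arc of $\partial\Omega\setminus Z$ is *tame* if $g>0$ on it and the leaf of each of its points meets $\partial\Omega$ at that point only. Its leaves may a priori be singletons.

The foot of a tame ray lies on a tame arc. Indeed, nearby leaves meet $\partial\Omega$ only near that foot. They are not chords, by Lemma 2.4. They are not boundary segments, since those would have positive $\sigma$-mass.

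Parametrize a tame arc clockwise by arclength, as $\gamma(t)$. Let $P_t$ be the tangent plane at $\gamma(t)$, $y(t)$ its slope, and $R(t)$ the length of the leaf. Where $R>0$, let $\xi=(\cos\theta,\sin\theta)$ be the direction from foot to tip. We take $\theta$ within $\pi/2$ of a continuous determination of the angle of the inner normal. Put
$$
j=\xi\times\dot\gamma\in(0,1],\qquad\omega=2g/R^2 .
$$
From here on, $r$ denotes distance from the foot.

### 4.1. Tame rays spread

The formulas below were found in [MZ, MRZ]. The point here is to obtain them without a $C^{1,1}$ bound or a lower bound on $R$.

**Proposition 4.1 (Equations along a tame arc).** *On a tame arc $R>0$ almost everywhere. If $t_1<t_2$ and $R(t_1),R(t_2)>0$, then*
$$
\theta(t_2)-\theta(t_1)\ge\int_{t_1}^{t_2}\omega\,dt, \tag{4.1}
$$
*with equality if $\inf_{[t_1,t_2]}R>0$. The function $y$ is locally absolutely continuous. Almost everywhere on the arc and on its rays, respectively,*
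$$
\dot\theta=\omega,\qquad\dot y=(3j+2R\omega)\,\xi^\perp,\qquad\Delta u=\frac{3j+2R\omega}{j+r\omega}. \tag{4.2}
$$

*Proof. Step 1. (Pointwise identities.)* The points of the arc with $R=0$ form a saturated set. It has zero $\sigma$-mass, and hence zero length.

Apply Lemma 2.2 to the other points' rays, with the foot at $r_-$. On the pieces where $\theta$ is Lipschitz in $s$, so is the foot parameter $t(s)$. We have $J_-=jt'$, $\beta_-=gt'$ and $\beta_+=0$. Thus
$$
\theta'=\omega t',\qquad q=(3j+2R\omega)t',\qquad J=(j+r\omega)t' .
$$
In particular $t'>0$ almost everywhere. This gives (4.2), with derivatives taken along the pieces. It also shows that the rays with feet in a Borel set $B$ cover the area
$$
\int_B(jR+g)\,dt\ge\int_Bg\,dt .
$$

*Step 2. (Monotonicity.)* Work on a compact subarc, where $g\ge g_0>0$. For small $\rho$, consider the compact set $K_\rho=\{R\ge\rho\}$ and one of its gaps $(t_-,t_+)$, of length $\ell$. The rays from the gap cover an area at least $g_0\ell$ and stay within $\rho$ of the gap. So $g_0\ell\le2\rho\ell+\pi\rho^2$, whence $\ell\le C\rho^2$.

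The rays at $t_\pm$ leave the disc $D=B_{\rho-\ell}(\gamma(t_-))$ without meeting. They exit in the same order as their feet, so $\theta(t_+)\ge\theta(t_-)-C\ell/\rho$. If $\theta(t_+)\le\theta(t_-)$, the part of $\Omega\cap D$ between them has area at most $C\rho\ell$. The rays from the gap lie in this part together with the annulus $B_{\rho+\ell}(\gamma(t_-))\setminus D$. This gives $g_0\ell\le C\rho\ell$, which is false for small $\rho$. So $\theta$ increases across every gap.

Locally the rays of $K_\rho$ cross a common segment, and $\theta$ is a Lipschitz function of $s$ on a compact set. Its increment is then the integral of $\theta'=\omega t'$ plus the sum of its increments across the gaps. Therefore
$$
\theta(t_2)-\theta(t_1)\ge\int_{K_\rho\cap[t_1,t_2]}\omega\,dt\qquad(t_1<t_2\text{ in }K_\rho),
$$
with equality when there are no gaps. Letting $\rho\to0$ proves (4.1).

*Step 3. (Absolute continuity.)* By (4.1), $R\omega=\sqrt{2g\omega}$ is locally integrable. Approximate $\gamma([t_1,t_2])$, uniformly and in length, by convex polygonal paths in $\Omega$ with generic sides. Each ray crosses such a path at most twice. By upper semicontinuity, the feet of the crossing rays lie within $o(1)$ of the subarc. In the limit,
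$$
|y(t_2)-y(t_1)|\le3(t_2-t_1)+2\int_{t_1}^{t_2}(3j+2R\omega)\,dt .
$$
Thus $y$ is absolutely continuous. Almost everywhere, the derivatives of $y$ and of the monotone function $\theta$ agree with those found in Step 1. ∎

### 4.2. The obstacle and two barriers

As in [MRZ], we compare $u$ with the extension obtained by prolonging the rays. Here we must allow $\theta$ to jump.

Let $[t_1,t_2]$ lie in the closure of a tame arc, with $\theta_1\le\theta\le\theta_2$ on $(t_1,t_2)$. Assume that all directions with angle in $[\theta_1,\theta_2]$ satisfy $\xi\times\dot\gamma\ge c>0$ along this subarc. Complete the graph of $\theta$ by vertical segments to a monotone curve from $(t_1,\theta_1)$ to $(t_2,\theta_2)$, and parametrize it by $\tau=t+\theta$.

The half-lines $\gamma(t)+r\xi(\theta)$, $r>0$, are disjoint. On the region $\mathcal N$ which they sweep, $(r,\tau)$ are locally biLipschitz coordinates. Both facts follow from
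$$
\xi\times\big(\gamma(t')+r'\xi'-\gamma(t)-r\xi\big)\ge c(t'-t)+r'\sin(\theta'-\theta)\qquad(\tau'>\tau),
$$
where primes mark a second point.

Define $\bar u=P_t$ on the half-lines from $\gamma(t)$, and put $v=u-\bar u$. Since $\dot y\cdot\xi=0$, we have $D\bar u=y(t)$. So $\bar u$ is locally $C^{1,1}$ for $r>0$, with $D^2\bar u=\Delta\bar u\,\xi^\perp\otimes\xi^\perp$. Almost everywhere, $\Delta\bar u$ is given by the last formula of (4.2) where $dt/d\tau>0$, and vanishes where $dt/d\tau=0$.

Thus $\bar u$ is convex on the convex set $\overline{\mathcal N}\cap\overline\Omega$. There $v\ge0$, and $v$ vanishes, together with $Dv$, exactly on the leaves issuing from $\gamma([t_1,t_2])$. Almost everywhere in $\Omega_2\cap\mathcal N$ we have $D^2v\le3I$, and either $\Delta v=3$ or
$$
\Delta v=\frac{(3r-2R)\,\omega}{j+r\omega}\ge\frac{2g}{2g+R}. \tag{4.3}
$$

**Lemma 4.2 (Gaps between long rays are filled).** *Let $Q$ be a convex region bounded by an arc of length $\ell$, two nonconverging segments of length $\rho$ issuing from its ends, and the segment $M$ joining their far ends. Let $0\le v\in C^1(Q)$ vanish on $\partial Q\setminus M$. Suppose that $Dv=0$ on $\{v=0\}$, and that $D^2v\le3I$ and $\Delta v\ge f_0>0$ in $\{v>0\}$.*

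1. *We have $v=0$ at all points of $Q$ at distance at least $C(f_0)|M|$ from $M$.*
2. *Suppose the two segments make an angle at most $\alpha<\pi/2$. There is $c=c(\alpha,f_0)>0$ such that, if $\ell\le c\rho$, then $v=0$ within distance $c\rho$ of the arc.*

*Proof.* The upper Hessian bound gives $v\le\frac38|M|^2$ on $M$. If $v(z)>0$, the function $v-\frac{f_0}4|\cdot-z|^2$ is subharmonic in $\{v>0\}$, positive at $z$, and negative on $\{v=0\}$. So it is positive somewhere on $M$. This proves (1).

For (2), fix $\alpha'\in(\alpha,\pi/2)$ and $\mu\in(2,\pi/\alpha')$. The region $Q$ lies in a sector of opening $\alpha'$ whose vertex $x_*$ is within $C\ell$ of the arc. In this sector there is a harmonic function comparable to $|x-x_*|^\mu$. Since $v$ is subharmonic and $v\le C\rho^2$ on $M$,
$$
v\le C\rho^{2-\mu}|x-x_*|^\mu\quad\text{in }Q .
$$
If $\epsilon$ is a small fixed multiple of $\rho$, this gives $v<f_0\epsilon^2/16$ on $Q\cap\partial B_\epsilon(x_*)$. The argument for (1), applied in $Q\cap B_\epsilon(x_*)$, shows that $v=0$ on $Q\cap B_{\epsilon/2}(x_*)$. ∎

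*Proof of Theorem 1.2(1).* Let $x_0=\gamma(t_0)$ and fix $\rho<R(t_0)$. Choose a relative interior point of the ray at distance more than $\rho$ from its foot. By Lemma 2.3(2), no half-disc centred at this point and bounded by the ray lies in $\Omega_2$. So other rays approach the point from both sides.

By upper semicontinuity, and since rays do not cross, we obtain $t_-<t_0<t_+$ arbitrarily close to $t_0$, with $R(t_\pm)\ge\rho$ and $\theta(t_\pm)$ arbitrarily close to $\theta(t_0)$.

Construct $\bar u$ from one such pair. All nontrivial leaves passing near the given ray have feet between this pair, so near that ray $\{v>0\}\cap\Omega\subset\Omega_2$. Apply Lemma 4.2(1) to the regions bounded by closer and closer pairs. By (4.3), $f_0$ stays bounded below, while $|M|\to0$. Hence $\liminf_{t\to t_0}R(t)\ge\rho$.

With upper semicontinuity, this shows that $R$ is continuous at $t_0$, and likewise wherever $R>0$. By Proposition 4.1, $\theta$ and $y$ are then $C^1$ near $t_0$, and $\bar u$ is $C^2$. Near the ray, $\Omega_2=\{r>R\}$, and $\Delta u$ is bounded by (4.2). Since $u$ is convex, it is $C^{1,1}$ there. ∎

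## 5. On the smoothness of the tame free boundary

### 5.1. The ray length is Lipschitz

We look at $\Omega_2$ through the holomorphic function $u_1+i(3x_2-u_2)$, with the $x_1$-axis along a ray. The inverse of this function lives on a half-disc, where linear estimates apply.

*Proof of Theorem 1.2(2).* Fix $t$ near $t_0$. Choose coordinates $z=x_1+ix_2$ with the tip of the ray $t$ at the origin and $\xi(t)=e_1$. Subtract $P_t$ from $u$ and $\bar u$. All constants and neighbourhoods below are uniform for $t$ near $t_0$.

Near the origin, the half-line through $x$ has a label $t'$ such that $t'-t$ is comparable to $x_2$ and has the same sign. Also $r=R(t)+x_1+O(|x_2|)$. On each ray $t'\ne t$ we have $u_1<0$, because $\dot y_1=-|\dot y|\sin\theta$ and $\theta$ increases through zero at $t$. Finally, $\bar u$ and $D\bar u$ vanish on the $x_1$-axis, and
$$
\bar u_{22}(0)=3-f,\qquad f=\frac{2g}{2g+jR}(t)\ge c>0 .
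$$

*Step 1. (The hodograph map.)* Choose a box $[-b,b]\times[-b',b']$ on which $\bar u_{22}\le3-f/2$. Take $b'$ so small that its left side is covered by rays and $u_1\ge c_1>0$ on its right side.

For $0\le p\le c_1$ and $(p,x_2)\ne(0,0)$, the equation $u_1(x_1,x_2)=p$ has a unique solution $x_1=X(p,x_2)$ in the box. This point lies in $\Omega_2$, and $X$ increases with $p$. Setting $X(0,0)=0$ makes $X$ continuous, because $R$ is continuous.

Put $h=3x_2-u_2$. Since $\Delta u=3$, the function $\zeta=p+ih=u_1+ih$ is holomorphic in $\Omega_2$. At fixed $p$,
$$
\frac{\partial h}{\partial x_2}=3-\frac{\det D^2u}{u_{11}}\in(0,3]. \tag{5.1}
$$

Let $m(x_2)=\min_{|x_1|\le b}u(x_1,x_2)=u(X(0,x_2),x_2)$. Then $m(0)=m'(0)=0$ and $0\le m''\le3$. On $p=0$ we have $h=3x_2-m'(x_2)$. Moreover
$$
(m')^2\le6m\le6\,\bar u(-b,x_2)\le3(3-f/2)\,x_2^2 .
$$
So on $p=0$ the quantities $h$ and $x_2$ are comparable and have the same sign.

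Together with (5.1), this shows that $(p,x_2)\mapsto\zeta$ is a homeomorphism whose image contains a half-disc $D=\{|\zeta|\le\epsilon,\ p\ge0\}$. The inverse $z(\zeta)$ is bounded and continuous on $D$, is holomorphic inside, and has $z(0)=0$. On $p=0$ it satisfies $|\operatorname{Im}z|\le C|h|$.

*Step 2. (From $\operatorname{Im}z$ to $R$.)* Suppose that
$$
|\operatorname{Im}z|\le C|\zeta|^\alpha\quad\text{on }D \tag{5.2}
$$
for some $\alpha\in(0,1]$. The interior gradient estimate gives $|z'(\zeta)|\le C|\zeta|^\alpha/p$ near $0$. Integrate it from $0$ to $|\zeta|+ih$, and then horizontally to $\zeta$. This yields
$$
|z(\zeta)|\le C|\zeta|^\alpha\log(2|\zeta|/p).
$$

Given a small $x_2\ne0$, take $p=|x_2|^{1/\alpha}$. By (5.2), $|\operatorname{Im}z(p)|\le C|x_2|$. By (5.1), the image of $(p,x_2)$ then has $|\zeta|\le C|x_2|$. Therefore
$$
X(0,x_2)\le X(p,x_2)\le C|x_2|^\alpha\log\big(C|x_2|^{1-1/\alpha}\big).
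$$
The right side is at most $C|x_2|^\nu$, where $\nu=\frac12$ if $\alpha=\frac34$, and $\nu=1$ if $\alpha=1$.

The point $(X(0,x_2),x_2)$ lies in $\Omega_2$, so its label $t'$ satisfies
$$
R(t')\le R(t)+C|t'-t|^\nu .
$$
As $x_2$ varies, these labels fill a punctured neighbourhood of $t$. Exchanging $t$ and $t'$ shows that $R\in C^{0,\nu}$.

*Step 3. (Hölder continuity.)* Comparing $\pm\operatorname{Im}z$ with $C\operatorname{Re}\zeta^{3/4}$ proves (5.2) for $\alpha=\frac34$. So $R\in C^{0,1/2}$. Since $\partial\Omega$ is $C^{1,1}$, it follows that $D^2\bar u\in C^{0,1/2}$.

*Step 4. (Lipschitz continuity.)* We now know that $|X(0,x_2)|\le C|x_2|^{1/2}$, and that $(-C|x_2|^{1/2},x_2)$ lies on a ray. Use $u\ge\bar u$ at the first of these points and $u=\bar u$ at the second. This gives
$$
m(x_2)=\tfrac12(3-f)x_2^2+O(|x_2|^{9/4}).
$$
As $|m''|\le3$, interpolation yields $m'=(3-f)x_2+O(|x_2|^{9/8})$. Thus
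$$
\operatorname{Im}z-h/f=O(|h|^{9/8})\quad\text{on }p=0 .
$$
On that line $-\operatorname{Re}\zeta^{9/8}$ is a positive multiple of $|h|^{9/8}$. So $\pm(\operatorname{Im}z-h/f)$ is dominated on $\partial D$, and hence on $D$, by $C'p-C\operatorname{Re}\zeta^{9/8}$ for suitable constants. This proves (5.2) for $\alpha=1$, and Step 2 shows that $R$ is Lipschitz. ∎

### 5.2. Smoothness and analyticity

*Proof of Theorem 1.2(3).* For smoothness we use the bootstrap of [MRZ, Theorem 1.3(4)]. It rests on the following result [C, KN, B]. Let $v\ge0$ solve $\Delta v=F\,1_{\{v>0\}}$, with $F>0$ and $F\in C^{k,\alpha}$, $0<\alpha<1$. Then the free boundary is $C^{k+1,\alpha}$ near each of its points at which $\{v=0\}$ has positive density.

In our case $F=3-\Delta\bar u$, and the density condition holds since $R$ is Lipschitz. If $R\in C^{k,\alpha}$, the differential equations (4.2) give $\theta,y\in C^{k+1,\alpha}$. So $F\in C^{k,\alpha}$ and $\Gamma\in C^{k+1,\alpha}$. The Lipschitz bound makes $\Gamma$ transversal to the rays, so $R\in C^{k+1,\alpha}$. Thus $R$ and $\Gamma$ are smooth. By Schauder theory, $u|_{\Omega_2}$ is smooth up to $\Gamma$.

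For analyticity we adapt Lewy's continuation method [Le]. The function $H=\frac12(u_1-iu_2)-\frac34\bar z$ is holomorphic in $\Omega_2$. On $\Gamma$ we have $z=\gamma+Re^{i\theta}$ and $H=\frac12\bar y-\frac34\bar z$, with vectors viewed as complex numbers. Differentiating along $\Gamma$ and using (4.2) gives
$$
e^{i\theta}\,dH+\tfrac34e^{-i\theta}\,dz=\frac{ig}R\,dt .
$$
Consequently $U=(t,\theta,y_1,y_2)$ satisfies, along $\Gamma$,
$$
\frac{dt}{dz}=\frac R{ig}\Big(e^{i\theta}H'+\tfrac34e^{-i\theta}\Big),\qquad
\frac{d\theta}{dz}=\frac{2g}{R^2}\frac{dt}{dz},\qquad
\frac{d(y_1,y_2)}{dz}=\Big(3j+\frac{4g}R\Big)(-\sin\theta,\cos\theta)\frac{dt}{dz}.
$$
Here $R=e^{-i\theta}(z-\gamma_1(t)-i\gamma_2(t))$. When $\gamma$ is analytic, $R$, $g$ and $j$ extend to holomorphic functions of $(U,z)$, and $R$ and $g$ are nonzero at the tip.

Solve this system by Picard iteration in a small simply connected neighbourhood of the tip in $\overline{\Omega_2}$, starting from the given value at the tip. The solution is holomorphic inside and $C^1$ up to $\Gamma$. By uniqueness it agrees with the given real data on $\Gamma$, where $dt/dz\ne0$.

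So $z\mapsto t$ maps a one-sided neighbourhood of $\Gamma$ conformally onto a one-sided neighbourhood of the real axis. There $R$ and $\theta$ are holomorphic functions of $t$ with real boundary values. Schwarz reflection shows that they are analytic. ∎

## 6. The family of squares

Translate the square to $\Omega=(0,1)^2$, so that $x+(a,a)$ replaces $x$ in the Lagrangian. Now $T_s=\{x_1+x_2\le s\}\cap\overline\Omega$. On the left edge $\gamma(t)=(0,t)$ and $g(t)=a-u_1(0,t)$.

By uniqueness, $u$ is symmetric about the diagonal, so each leaf meeting the diagonal is symmetric. By Theorem 1.1, $g\ge0$ on each closed edge.

### 6.1. The configuration of leaves

**Lemma 6.1 (All chords are blunt).** *The set $Z$ has interior and misses the top and right edges. Every chord is $\Lambda_s$ for some $s\in(0,1)$, and then $Z\subset T_s$ and $g(s)=G(s)$.*

*Proof.* Being symmetric, $Z$ is not a boundary segment. So it has interior, and $Du=0$ on it. If it met the top or right edge, we would have $g=-(a+1)<0$ there.

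A chord either is symmetric or misses the diagonal. In both cases it cuts off a right triangle $T$ with legs on two edges. On each leg, the integrand of (2.3) equals the value of $g$ at an end of the chord. So $\sigma(T)>0$ and $Z\subset T$.

Since $Z$ meets the diagonal, this excludes the upper left and lower right corners, including the case where the chord is the diagonal. At the upper right corner, the chord would carry $Du=(b,b)$ with $b\ge a+1$. But $Du=0$ further along the diagonal, contradicting convexity. So the chord is $\Lambda_s$ with $s<1$, and (2.3) reads $1=\frac32s^2+2s\,g(s)$. ∎

We now prove parts (1)–(3) of Theorem 1.3, apart from the assertions that every leaf with $s_1<t<s_2$ is a ray and that the tips form analytic arcs. Following the monotonicity of $g$ along the edges is the strategy of [MRZ].

*Step 1. (Tame arcs on an edge.)* If $g>0$ at a point of an open edge, its leaf is not a boundary segment, since that would have positive mass. On a tame arc, measure $\theta$ from the inner normal. By Proposition 4.1, $\theta$ is strictly increasing, $\int\omega\,dt\le\pi$, and $\dot g=|\dot y|\sin\theta$. The finiteness of the integral shows that
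$$
\text{at an end $t_*$ of the arc with $g(t_*)>0$, no bound $R\le C|t-t_*|$ holds nearby.} \tag{6.1}
$$

If $\theta>0$ somewhere, then $g$ increases from there to the upper end of the arc, and the rays lean towards that end by a definite angle. If $\theta<0$ somewhere, the same holds for the lower end. By (6.1), such an end is not a vertex, because the adjacent edge would stop the rays.

On the top and right edges, every component of $\{g>0\}$ is a tame arc, by Lemma 6.1. At each of its ends, either $g=0$ or the end is a vertex. So there is no such component, and $g=0$ on these edges.

*Step 2. (The left edge.)* Put $d(t)=(u_2-u_1)(0,t)$ and $B=\{d=0\}$. Then $d(0)=0$ and $d(1)=1+g(1)\ge1$. For $t\in B$, symmetry shows that $\Lambda_t$ lies in a single leaf. Conversely, $B$ contains the points of $Z$ and the ends of chords on this edge. So the components of $\{g>0\}\setminus B$ in $(0,1)$ are tame arcs.

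Let $(t_-,t_+)$ be one of them. If $\theta>0$ somewhere, then $t_+\in B$, and $\Lambda_{t_+}$ stops the rays, contradicting (6.1). So $\theta<0$, $g$ is decreasing, and $0<t_-\in B$. If $\theta<-\pi/4$ somewhere, then $\Lambda_{t_-}$ stops the rays, again contradicting (6.1). Hence
$$
-\pi/4<\theta<0,\qquad \dot d=|\dot y|(\cos\theta+\sin\theta)>0 .
$$

Each component of $[0,1]\setminus B$ thus consists of at most one tame arc, starting at its lower end, followed by an interval on which $g=0$. On that interval $u_1=a$ and $u_2$ is nondecreasing. So $d$ is nondecreasing on the whole component and cannot return to zero.

Therefore $B=[0,s_1]$ with $s_1<1$. There is at most one tame arc $(s_1,s_2)$; put $s_2=s_1$ if there is none. We have $g=0$ beyond $s_2$, and $g(s_2)=0$ unless $s_2=1$.

*Step 3. (Exclusion and blunt rays.)* Suppose $s_1=0$. Then there is no tame arc and $g\equiv0$. So $u_1,u_2\ge a\ge0$ by convexity. As $Z$ has interior, it then contains a neighbourhood of the corner, contradicting $s_1=0$.

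For $0<s\le s_1$, the segment $\Lambda_s$ either lies in $Z$ or is a chord with $Z\subset T_s$. The latter is impossible for small $s$. This defines $s_0>0$, and Lemma 6.1 gives parts (1) and (2).

In particular $g$ is nonincreasing along the left edge, and $g(0)=a$. If $a=0$, then $g\equiv0$ and $s_0=s_1=s_2$.

If $a>0$, we claim that $g(s_1)>0$, so that $s_2>s_1$. Otherwise $\Lambda_{s_1}$ is a chord beyond which $g=0$. Lemma 2.3 then gives $u=P_{s_1}+\frac34(x_1+x_2-s_1)^2$ beyond it. This contradicts $u_1=a+1$ on the right edge.

*Step 4. (There are no other rays.)* Let $N$ be the closed boundary arc from $(0,s_2)$ through $(1,1)$ to $(s_2,0)$. On it $g=0$ almost everywhere. If a ray had its foot in the relative interior of $N$, all nearby leaves would meet $\partial\Omega$ only in $N$. Parts (1) and (3) of Lemma 2.3 exclude this.

If a ray had its foot at an end of $N$, then $\Delta u=3$ along one side of it. Lemma 2.3(2) would give parallel rays nearby, with feet in the relative interior of $N$. These have just been excluded.

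### 6.2. The global $C^{1,1}$ bound

**Proposition 6.2 (Ray length dominates normal distortion).** *For $a>0$ there is $c>0$ such that $R\ge cg$ on $(s_1,s_2)$.*

*Proof.* Construct $\bar u$ as in §4.2 from $[s_1,s_2]$, with $\theta_1=-\pi/4$ and $\theta_2=0$. By §6.1, the interior points of $\{v>0\}$ above the diagonal lie in $\Omega_2$.

Fix $t\in(s_1,s_2)$, and put
$$
g_0=g(t)\le a,\qquad \rho=\eta g_0,\qquad \ell=\eta^2g_0 ,
$$
where $\eta\le\frac1{10}$ is small and depends only on $a$. We have $|\dot g|\le3+2\sqrt{2g\omega}$ and $\int\omega\,dt\le\pi/4$. By the Cauchy–Schwarz inequality, $g$ drops by at most $3\ell+3\sqrt{g_0\ell}\le g_0/2$ between $t$ and $t+\ell$. As $g$ is decreasing,
$$
g\ge g_0/2\quad\text{on }[t-\ell,t+\ell]\cap[s_1,s_2]. \tag{6.2}
$$

If $t-\ell>s_1$, then $\int_{t-\ell}^tg_0R^{-2}\le\pi/4$. So some $t_-\in(t-\ell,t)$ has $R(t_-)^2\ge g_0\ell=\rho^2$. If $t-\ell\le s_1$, take $t_-=s_1$, and use in place of a ray the initial part of $\Lambda_{s_1}$, which lies in the leaf of $\gamma(s_1)$.

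*Case 1: $t+\ell<s_2$.* In the same way, some $t_+\in(t,t+\ell)$ has $R(t_+)\ge\rho$. The segments of length $\rho$ from $t_\pm$ bound a region $Q$ as in Lemma 4.2, with angle at most $\pi/4$. For small $\eta$ it lies above the diagonal.

In $Q\cap\{v>0\}$, wherever (4.3) applies, we have $R<r\le\operatorname{diam}Q\le g_0$. So (4.3) and (6.2) give $\Delta v\ge\frac12$. The arc has length at most $2\eta\rho$. For small $\eta$, Lemma 4.2(2) therefore yields $R(t)\ge c\rho$.

*Case 2: $t+\ell\ge s_2$.* By (6.2), $g(s_2)>0$, so $s_2=1$. For small $\eta$ we have $t-\ell>s_*:=(1+s_1)/2$. Hence $\theta(t_-)\ge\theta(s_*+)>-\pi/4$.

The top edge lies on the last half-line of $\mathcal N$, and $u_2=\bar u_2=a+1$ on it. So the even reflection of $v$ across this edge is $C^1$ and satisfies the same inequalities as in Case 1. Apply Lemma 4.2(2) to the region between the ray at $t_-$ and its reflection. Its angle is at most $2|\theta(s_*+)|<\pi/2$, and its arc has length at most $4\eta\rho$. Again $R(t)\ge c\rho$. ∎

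Thus every $\gamma(t)$ with $s_1<t<s_2$ is the foot of a tame ray. Theorem 1.2 shows that the tips form an analytic arc, which completes part (3).

On these rays $j\ge1/\sqrt2$, so (4.2) gives
$$
\Delta u\le3+\frac{4g}{jR}\le C .
$$
On the blunt rays, $\Delta u=-2G'(s)\le s_0^{-2}+\frac32$. Almost everywhere else $\Delta u\in\{0,3\}$. Since $u$ is convex, $u\in C^{1,1}(\overline\Omega)$.

### 6.3. The onset of blunt bunching

*Proof of Theorem 1.3(4). Step 1. (A bound on $g(s_1)$.)* We show that $g(s_1)<1$ for every $a$. Suppose not.

We have $g(s_1)\le G(s_1)$. This is Lemma 6.1 if there are blunt rays, and otherwise follows from $\sigma(T_{s_0})\le\sigma(Z)=1$. Hence $s_1<\frac25$.

Put $\phi=-\theta\in(0,\pi/4)$, so that $\dot\phi=-\omega$. Tame rays do not reach the diagonal, so $R<t/(\cos\phi+\sin\phi)$. As long as $g\ge\frac12$, it follows that
$$
\frac1{s_1}-\frac1t\le\int_0^{\pi/4}\frac{d\phi}{(\cos\phi+\sin\phi)^2}=\frac12 .
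$$
Thus $R<t<\frac12$ and $t-s_1<\frac1{10}$. From $-\dot g=\sin\phi\,(3\cos\phi+2R\omega)$ we get
$$
g(s_1)-g(t)\le\frac3{20}+1-\frac1{\sqrt2}<0.45 .
$$
So $g>0.55$ and $t<\frac12$ along the entire tame arc. This is impossible, since the arc ends with $g=0$ or $t=1$.

In the absence of blunt rays, $g(s_1)=a$. So blunt rays exist whenever $a\ge1$.

*Step 2. (Changing $a$.)* Take any $a$ with blunt rays, and set $a_0=G(s_1)=g(s_1)\in(0,1)$. For $a'\ge a_0$, define a continuous function $u'$ by
$$
u'=\int_0^{x_1+x_2}\big(a'-G(s)\big)_+\,ds\quad\text{on }T_{s_1},\qquad
u'=u+(a'-a)(x_1+x_2)+\text{const}\quad\text{elsewhere}.
$$
It is $C^1$, convex and nonnegative. Its zero set is $T_{s_0'}$, where $G(s_0')=a'$. Let $\sigma'$ be its variational derivative for the parameter $a'$. We check (2.1) on three regions.

- Outside $T_{s_1}$ we have $\sigma'=\sigma$, and $u'-u$ is affine. Lemma 2.1(3) applies.
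- On $T_{s_0'}$ we have $\sigma'\ge0$ and $u'=0$.
- On $\Lambda_s$, for $s_0'<s<s_1$, the measure $\sigma'$ consists, per unit $ds$, of a mass $G(s)>0$ at each end and a uniform mass $s(3+2G'(s))=-2G(s)$. This is nonnegative on convex functions and annihilates affine ones.

So $u'$ is the minimizer for $a'$. It has blunt rays for $a'>a_0$ and none for $a'=a_0$.

If some $a''<a_0$ had blunt rays, the same construction started from $a''$ would give blunt rays at $a_0$. This proves part (4), except for the lower bound on $a_0$.

*Step 3. (The lower bound.)* Take $a>a_0$. On the tame arc $g\le a_0$, and
$$
\dot d=(3\cos\phi+2R\omega)(\cos\phi-\sin\phi)\le3+2\sqrt{2a_0\omega}\,(\cos\phi-\sin\phi).
$$
Beyond $s_2$ we have $\dot d=u_{22}\le3$. Now $d(s_1)=0$, $d(1)\ge1$, and
$$
\int_0^{\pi/4}(\cos\phi-\sin\phi)^2\,d\phi=\frac\pi4-\frac12 .
$$
The Cauchy–Schwarz inequality therefore gives
$$
1\le3(1-s_1)+2\sqrt{2a_0(1-s_1)\big(\tfrac\pi4-\tfrac12\big)} .
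$$
If $s_1\ge\frac34$, then $a_0\le G(\frac34)=\frac5{48}$, and the right side is less than $0.994$. Hence $s_1<\frac34$ and $a_0>\frac5{48}>\frac1{10}$. ∎
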